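\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}

\title{Planar Distance Oracles with Near-Linear Space\\ and Polylogarithmic Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a polynomial, how fast an exact distance oracle of size $S\ge n\log^5 n$ can answer queries in a directed weighted planar graph. We give
(i) an oracle with space $O(n\log^5 n)$ and query time $O(\log^4 n)$,
(ii) an oracle with space $O(n^{1+\epsilon})$ and constant query time, for any constant $\epsilon>0$, and
(iii) an unconditional lower bound showing that constant query time needs space $n^{1+\Omega(1)}$.
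More generally, for $S=n^{1+1/t}$ the best query time lies between $\Omega(t)$ and $O(t^9)$.
\end{abstract}

\section{Introduction}

A \emph{distance oracle} stores a graph and reports the distance between any two query vertices. It is judged mainly by its size and its query time. A table of all distances is fast but quadratic, and the graph itself is small but slow to search. We ask how close one can get to the better side of both when the graph is planar and the answers must be exact.

\paragraph{Distance oracles for planar graphs.}
Oracles based on separators reach query time $\tilde O(n/\sqrt S)$ with space $S$~\cite{FR,MS}. After Cabello~\cite{Cab} applied Voronoi diagrams to the planar diameter problem, polylogarithmic query time was obtained with space $O(n^{5/3})$~\cite{CDW} and then $O(n^{3/2})$~\cite{GMWW}. Charalampopoulos, Gawrychowski, Mozes and Weimann~\cite{CGMW} achieved space $n^{1+o(1)}$ and query time $n^{o(1)}$ together. Their main open question was whether linear or nearly linear space is compatible with constant or polylogarithmic query time.

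The best known bounds are those of Long and Pettie~\cite{LP} and of the journal paper~\cite{JACM}. As $\langle$space, query time$\rangle$ pairs they are
\[
\langle n\log^{2+o(1)}n,\ n^{o(1)}\rangle,\qquad
\langle n^{1+o(1)},\ \log^{2+o(1)}n\rangle,\qquad
\langle n^{4/3+o(1)},\ \log^{1+o(1)}n\rangle .
\]
Mozes and Prigan~\cite{MP} recently showed how to build the first two in $n^{1+o(1)}$ time. These two come from a recursion that branches in two at every level, so space $n^{1+1/t}$ costs a factor $2^{\Theta(t)}$ in the query time. Constant query time with truly subquadratic space, namely $O(n^{5/3+\epsilon})$, is known for unweighted undirected graphs~\cite{FMW}. We know of no earlier nontrivial lower bound.

\paragraph{Our results and techniques.}
We answer the question of~\cite{CGMW} for nearly linear space: polylogarithmic query time is possible, and constant query time is not. For directed weighted planar graphs we obtain the following tradeoffs (Theorem~\ref{main} and Corollary~\ref{cor:tradeoffs}).
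\begin{enumerate}
\item[(i)] $\langle O(n\log^5 n),\ O(\log^4 n)\rangle$;
\item[(ii)] $\langle O(n^{1+\epsilon}),\ O(1)\rangle$, for any constant $\epsilon>0$;
\item[(iii)] $\langle n^{1+o(1)},\ O(\varphi(n))\rangle$, for any function $\varphi(n)\to\infty$.
\end{enumerate}
For undirected graphs, (i) improves to $\langle O(n\log^2n),O(\log^2 n)\rangle$. We also prove that an oracle with $S$ words of $\Theta(\log n)$ bits needs query time $\Omega(\log n/\log(S\log n/n))$ (Theorem~\ref{lower}). Our preprocessing takes polynomial time; we do not match the preprocessing time of~\cite{MP}.

\paragraph{Excluding one of three intervals.}
A shortest $u$-to-$v$ path that crosses a separator once minimizes a sum $f_u(x)+g_v(x)$ over the crossing point $x$. We look for $x$ in a tree of intervals of the separator. On a short interval $J$, many vertices have the same vector up to an additive constant, and each level of the tree has only linearly many such \emph{classes}. This is the principle behind the multiple-source shortest paths structures of Klein~\cite{Klein} and especially of Das et al.~\cite{DKPW}. We can therefore afford $O(1)$ words per class.

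The optimum lies in the left half of $J$, in its right half, or outside $J$. As in the point location of~\cite{GMWW,LP}, a vertex of the Voronoi diagram of $u$ can exclude one of these options. However, that vertex depends on $u$, and not just on its class. Our main idea is to store two such tests. One belongs to the class of $u$ and is tuned to the values that favor $J$ most. The other belongs to the class of $v$ and is tuned to the values that favor $J$ least. Together they exclude one option for \emph{every} pair of vertices from the two classes. Hence only two intervals survive at each level, and the exponential branching disappears.

Section~\ref{sec:undir} presents this test and the undirected oracle. Section~\ref{sec:dir} treats directed graphs, where a shortest path may cross a separator many times, and proves the full tradeoff. Section~\ref{sec:lower} proves the lower bound.

\section{Preliminaries}

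We work in the word RAM. An edge length occupies $O(1)$ words, and lengths can be added, subtracted and compared in constant time. The input is a directed plane graph $G$ with $n$ vertices and no negative cycles. By standard transformations, we assume that $G$ is connected, lengths are nonnegative, every vertex has at most three neighbors, and every edge is present in both directions (a missing arc gets a huge length). Connected subgraphs are then strongly connected. We write $|H|$ for the number of vertices of $H$ and $d_H$ for distances in $H$.

We perturb the lengths, and do so again whenever we modify a graph, so that they are positive and shortest paths are unique in every subgraph. The perturbation only guides the preprocessing. A query follows pointers, compares ranks, and finally takes the minimum of some sums of stored numbers. If the perturbation is small enough, these numbers can be stored without it.

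\paragraph{Bitonic families.}
View the indices $[k]=\{1,\dots,k\}$ cyclically. Four indices $x_1,x_2,x_3,x_4$ in cyclic order \emph{alternate} in a vector $D$ if
\[\max(D(x_1),D(x_3))<\min(D(x_2),D(x_4)).\]
The vector is \emph{bitonic} if no four indices alternate. Equivalently, every set $\{x: D(x)\le\theta\}$ is a cyclic interval. A finite family of vectors is \emph{bitonic} if the difference of any two members is bitonic. Restricting to a subset of the indices preserves this property.

We use planarity mostly through one fact:
\begin{quote}
$(*)$ If $s_1,s_2,s_3,s_4$ lie on a face in this order, then a connected subgraph containing $s_1,s_3$ meets every connected subgraph containing $s_2,s_4$.
\end{quote}
The next lemma is known; see Li and Parter~\cite{LiP} and Zheng and Prigan~\cite{ZP}.

\begin{lemma}\label{bitonic}
Let $s_1,\dots,s_k$ lie in this order on a face of a strongly connected plane graph. The vectors $x\mapsto d(s_x,v)$, over all vertices $v$, form a bitonic family. So do the vectors $x\mapsto d(v,s_x)$.
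\end{lemma}
\begin{proof}
Let $D(w)=d(w,v)-d(w,v')$. By the triangle inequality, $D$ does not increase along a shortest path to $v$ and does not decrease along a shortest path to $v'$. If four of the vertices alternate, the paths from the two low ones to $v$ are disjoint from the paths from the two high ones to $v'$. This contradicts $(*)$. For the second claim, reverse all arcs.
\end{proof}

\paragraph{Trees of intervals.}
Fix an integer $\rho\ge2$ and let $h=\lceil\log_\rho n\rceil$. The reader may take $\rho=2$ until Section~\ref{sec:fan}. We organize $[k]$ in a tree of height $O(h)$. The root is $[k]$, each internal node is an interval that is split into at most $\rho$ child intervals, and the leaves are singletons on a common level.

Two vectors are in the same \emph{class on an interval $J$} if their difference is constant on $J$. For a family $\F$, let $\|\F\|$ be $|\F|$ plus the number of pairs (node, class on that node).

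\begin{lemma}[cf.~\cite{Klein,DKPW}]\label{links}
Let $\{g_v\}_{v\in U}$ be a bitonic family. Suppose each $v$ has $O(1)$ \emph{links} $(w,\ell)$, with $w\in U$, $\ell>0$ and $g_v\le g_w+\ell$ at all indices. Suppose also that at every index, with at most one exception for each $v$, some link of $v$ is tight. Call $v$ \emph{active} for $J$ if none of its links is tight on all of $J$. Then each $v$ is active for $O(1)$ nodes per level, and every class on $J$ contains an active element. In particular $\|\{g_v\}\|=O(h|U|)$.
\end{lemma}
\begin{proof}
A link is tight on the set $\{g_w-g_v\le-\ell\}$, which is a cyclic interval. If $v$ is active for $J$, then $J$ contains the exceptional index or the last index of one of these intervals. This proves the first claim. Following a link that is tight on all of $J$ preserves the class and decreases the values on $J$. Repeating this ends at an active element.
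\end{proof}

The lemma applies to the vectors $d(s_x,v)$ of Lemma~\ref{bitonic}, with the arcs entering $v$ as links. There at most one link is tight at each index. Hence the active vertex $\pi_J(v)$ reached in the proof lies on the shortest $s_x$-to-$v$ path for every $x\in J$, and $\pi_{J'}(v)=\pi_{J'}(\pi_J(v))$ for $J'\subseteq J$. Each $s_x$ with $x\in J$ is active for $J$. The same holds for the vectors $d(v,s_x)$.

\paragraph{Shortest path separators.}
Let $Q$ be a shortest path in a connected plane graph $H$. A \emph{$Q$-oracle} returns an upper bound on $d_H(u,v)$ that is exact whenever the shortest $u$-to-$v$ path in $H$ meets $Q$. The following reduction uses standard tools~\cite{LT,Fre,Tho}.

\begin{lemma}\label{sep}
If $Q$-oracles of size $O(\gamma|H|)$ and query time $O(\gamma')$ always exist, then $G$ has a distance oracle of size $O(\rho h\gamma n)$ and query time $O(h\gamma')$.
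\end{lemma}
\begin{proof}
Start with $H=G$; graphs of constant size store a table. Take a shortest path tree of $H$, triangulate, and consider the dual spanning tree formed by the other edges. Charge each vertex to an incident face. Choose bottom-up at most $\rho$ faces whose removal from the dual tree leaves components of charge at most $|H|/\rho$, and close this set under lowest common ancestors. Now at most two dual tree edges leave each component. Build a $Q$-oracle for the root path to every corner of a chosen face. There are $O(\rho)$ such paths.

For a component, the two leaving edges define fundamental cycles, whose vertices lie on four of these paths. Let $W$ consist of the vertices that are incident to a face of the component and are not on the four paths. All faces at a vertex of $W$ belong to the component. Hence the sets $W$ are disjoint, $|W|\le|H|/\rho$, and every neighbor of $W$ outside $W$ is on the four paths. A vertex in no set $W$ is on one of the $O(\rho)$ paths. Recurse on the connected components of each $H[W]$. The depth is $O(h)$.

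A query visits every $H$ in the recursion that contains both $u$ and $v$. It asks the four oracles of the set $W$ containing $u$, or the oracle of a path containing $u$, and returns the smallest answer. In the last $H$ that contains the whole shortest $u$-to-$v$ path, that path meets one of the queried paths.
\end{proof}

\paragraph{Ports.}
We bring the input of a $Q$-oracle into a convenient form. Paths through an end of $Q$ are handled by storing all distances to and from the two ends. We delete the ends and keep the component containing the rest of $Q$, which we rename $Q=q_1\dots q_k$. Each $q_x$ now has at most one edge outside $Q$.

Give $q_x$ two new neighbors $q_x^L$ and $q_x^R$, its \emph{ports}, one on each side of $Q$. If $q_x$ has an edge outside $Q$, the port on that side subdivides it. Any other port is joined to $q_x$ by arcs of length zero, and stands in for $q_x$ in queries. Finally, join the ports into a cycle $q_1^L,\dots,q_k^L,q_k^R,\dots,q_1^R$ by arcs of huge length. Distances between old vertices are unchanged, $H-Q$ is connected, and the ports lie on one face of $H-Q$.

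\section{An $O(n\log^2n)$-space $O(\log^2n)$-query oracle for undirected graphs}\label{sec:undir}

We first study an abstract problem. Let $\F$ and $\G$ be bitonic families on $[k]$. Let $M$ be any $k\times k$ matrix with entries in $\mathbb R\cup\{\infty\}$ and a finite diagonal. A query names $f\in\F$ and $g\in\G$, and we want to locate the pair $(x^*,y^*)$ that minimizes
\[f(x)+M(x,y)+g(y).\]
We perturb the finite entries of $M$ slightly and generically. Then different pairs $(x,y)$ never tie, for any of the finitely many pairs of vectors considered below.

\subsection{The three-way test}

Different classes may agree at many indices. The first lemma removes this degeneracy.

\begin{lemma}\label{markers}
Let $\G$ be bitonic, let $J$ be an interval, and let $\eta>0$. Insert new indices, called \emph{markers}, each next to an index of $J$. There is a linear map $g\mapsto\hat g$, to vectors on the enlarged index set, that commutes with adding constants and satisfies the following for all $g,g'\in\G$.
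\begin{enumerate}
\item[(a)] $\hat g-\hat g'$ is bitonic.
\item[(b)] $|\hat g-g|<\eta$ at the old indices.
\item[(c)] For any markers $p\ne p'$, we have $\hat g(p)-\hat g(p')=\hat g'(p)-\hat g'(p')$ if and only if $g$ and $g'$ are in the same class on $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Give each marker the value of a neighbor in $J$. Sweep over $J$ and the markers from left to right, replacing each value but the first by $(1-\varepsilon)$ times itself plus $\varepsilon$ times its left neighbor. Then do the symmetric sweep from right to left. Every step has its own $\varepsilon\in[0,1]$.

A step changes a set $\{D\le\theta\}$ only by giving one index the status of its neighbor, so cyclic intervals remain cyclic intervals. This gives (a), and (b) holds if all $\varepsilon$ are small.

Let $D=g-g'$. If $D$ is constant on $J$, then $\hat D(p)=\hat D(p')$. Otherwise we claim that $\hat D(p)-\hat D(p')$ is a nonzero polynomial in the coefficients $\varepsilon$. If the initial values at $p$ and $p'$ differ, set all coefficients to $0$. If they agree, some index of $J$ has another value. Coefficients in $\{0,1\}$ can copy that value to one of $p,p'$ without changing the other. This proves the claim. Choose small coefficients at which none of these finitely many polynomials vanishes.
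\end{proof}

Fix adjacent intervals $J_1,J_2$, and let $J=J_1\cup J_2$ and $J_3=[k]\setminus J$. For a class $c$ on $J$, shift its members so that they agree on $J$, and let $c^{\max}$ and $c^{\min}$ be their pointwise maximum and minimum. A vector \emph{prefers} $J_i$ if its minimum is attained only in $J_i$. With respect to a weight vector $\omega$, the class $c$ has
\begin{itemize}
\item color $i\in\{1,2\}$ if $\omega+c^{\max}$ prefers $J_i$;
\item color $3$ if $\omega+c^{\min}$ prefers $J_3$.
\end{itemize}
A class may have two colors, but never both $1$ and $2$.

\begin{lemma}\label{tripod}
Let $\G$ be bitonic and let $\Omega$ be a finite set of arbitrary weight vectors. One can label each $\omega\in\Omega$ and each class $c$ of $\G$ on $J$ with $O(1)$ words so that, from the two labels, a color that $c$ does not have with respect to $\omega$ is found in $O(1)$ time.
\end{lemma}
\begin{proof}
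Insert three markers so that the cyclic order is $p_2,J_1,p_3,J_2,p_1,J_3$. Apply Lemma~\ref{markers} with $\eta$ so small that all strict inequalities between values of a vector $\omega+g$ survive. The triple $(\hat g(p_1),\hat g(p_2),\hat g(p_3))$ depends, up to a common shift, only on the class of $g$.

Fix $\omega$. In the plane $\{\lambda\in\mathbb R^3:\lambda_1+\lambda_2+\lambda_3=0\}$, let $\Lambda_i$ be the closed set of those $\lambda$ for which, in some class of color $i$, the minimum of $\hat g(p_j)-\lambda_j$ over $j$ is attained at $j=i$.

\emph{The three sets have no common point.} Suppose $\lambda$ is one, witnessed by classes $c_1,c_2,c_3$. Let $x_i\in J_i$ be an index of the minimum that gives $c_i$ color $i$. Choose $g_1\in c_1$ and $g_2\in c_2$ with the largest value at $x_3$ in their classes, and $g_3\in c_3$ with the smallest. Then
\[\mu_i:=\omega(x_i)+\hat g_i(x_i)<\omega(x_j)+\hat g_i(x_j)\qquad(j\ne i).\]
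We shift each $g_i$, and $\mu_i$ with it, so that $\hat g_i(p_i)=\lambda_i$. Then $\hat g_i(p_j)\ge\lambda_j$ for all $j$.

Let $i$ maximize $\mu_i$, let $j$ and $l$ be the other two colors, and put $D=\hat g_i-\hat g_j$. We have
\[D(p_i)\le0\le D(p_j),\qquad D(x_i)<\mu_i-\mu_j<D(x_j),\qquad \mu_i-\mu_j\ge 0.\]
Suppose that $D(p_l)<D(p_j)$. Then $c_i\neq c_j$, so $D(p_i)<D(p_j)$ by Lemma~\ref{markers}(c). Up to reflection, the cyclic order is $p_i,p_j,x_i,p_l,x_j$. Let $p$ be whichever of $x_i,p_l$ has the smaller value of $D$. Then $p_i,p_j,p,x_j$ alternate, which is impossible. Hence $D(p_l)\ge D(p_j)$. This, and the same argument with $j$ and $l$ exchanged, give
\begin{align*}
\hat g_i(p_l)-\hat g_i(p_j)&\ge \hat g_j(p_l)-\hat g_j(p_j)\ge\lambda_l-\lambda_j,\\
\hat g_i(p_j)-\hat g_i(p_l)&\ge \hat g_l(p_j)-\hat g_l(p_l)\ge\lambda_j-\lambda_l.
\end{align*}
Both outer columns sum to zero, so equality holds throughout. By Lemma~\ref{markers}(c), $c_1=c_2=c_3$. But no class has both colors $1$ and $2$.

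\emph{The three sets do not cover the plane.} The KKM lemma~\cite{KKM} states that if three closed sets cover a triangle and the $i$th avoids the $i$th side, then they have a common point. For large $R$, the set $\Lambda_i$ avoids the side $\lambda_i=-R$ of the triangle $\{\lambda_1,\lambda_2,\lambda_3\ge-R\}$. So some $\lambda$ lies in none of the sets.

For this $\lambda$ and any class, an index $j$ minimizing $\hat g(p_j)-\lambda_j$ is a color that the class does not have. To find it we compare the differences $\hat g(p_j)-\hat g(p_l)$ with $\lambda_j-\lambda_l$. The labels are the ranks of these differences among all of them.
\end{proof}

Say that a pair of vectors has \emph{type} $i$ if both $x^*$ and $y^*$ lie in $J_i$. The next lemma is the heart of the paper.

\begin{lemma}[Three-way test]\label{test}
One can label the classes of $\F$ and $\G$ on $J$ with $O(1)$ words each so that, from the labels of the classes of $f$ and $g$, a type in $\{1,2,3\}$ that $(f,g)$ does not have is found in $O(1)$ time.
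\end{lemma}
\begin{proof}
Set $M(x,y)=\infty$ unless $x$ and $y$ lie in the same $J_i$. A pair that had a type keeps it, and now every pair has exactly one type. Raising the vectors on $J_3$ preserves types $1$ and $2$, and lowering them on $J_3$ preserves type $3$.

Apply Lemma~\ref{tripod} twice: to $\G$ with the weights $\omega_a(y)=\min_x(a^{\max}(x)+M(x,y))$ for all classes $a$ of $\F$, and to $\F$ with the weights $\omega_c(x)=\min_y(M(x,y)+c^{\min}(y))$ for all classes $c$ of $\G$. Let $a$ and $c$ be the classes of $f$ and $g$. The two applications return colors with the following meaning.
\[
\begin{array}{l|l|l}
 & \text{answer } i\in\{1,2\} & \text{answer } 3\\\hline
\text{first} & (a^{\max},c^{\max})\text{ is not of type } i & (a^{\max},c^{\min})\text{ is not of type } 3\\
\text{second} & (a^{\max},c^{\min})\text{ is not of type } i & (a^{\min},c^{\min})\text{ is not of type } 3
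\end{array}
\]
If the first answer is $i\le2$, then $(f,g)$ is not of type $i$, and we return $i$. Otherwise $(a^{\max},c^{\min})$ has type $1$ or $2$, so its type is the better of $J_1$ and $J_2$ for $(f,g)$. If the second answer is $i\le2$, then $J_i$ is the worse of the two, and we return $i$. If both answers are $3$, then $(a^{\min},c^{\min})$ is not of type $3$. Neither is $(f,g)$, and we return $3$.
\end{proof}

\subsection{The search}

A \emph{selection step} receives an internal node $I$ and the classes of $f$ and $g$ on $I$. It lists at most six children of $I$, which must include the child containing $y^*$ whenever $x^*,y^*\in I$. Suppose it uses $K$ words per class and $O(\tau)$ time. For $\rho=2$ it lists all children, and $K=\tau=1$.

\begin{lemma}\label{search}
With $O(\rho^2K(\|\F\|+\|\G\|))$ words, a query can compute in $O(h\tau)$ time at most two \emph{live} nodes per level, and the selected children of each. The parent of a live node is live, and every node that contains both $x^*$ and $y^*$ is live.
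\end{lemma}
\begin{proof}
Each class on a node points to its classes on the children. It also stores its labels for the $O(\rho^2)$ tests in which $J_1$ is a child and $J_2$ is the union of a run of children directly after it.

The root is live. To pass to the next level, collect the at most twelve selected children of the live nodes. While more than two remain, two of them are siblings. Take remaining siblings $I_1<I_2$ with no remaining node between them. Run the test with $J_1=I_1$ and with $J_2$ extending to the end of $I_2$. All other remaining nodes lie in $J_3$. According to the answer, discard $I_1$, or $I_2$, or all the others. At least one node is discarded, and a node containing both $x^*$ and $y^*$ never is. The survivors are live.
\end{proof}

\subsection{The oracle}\label{sec:oracle}

By Lemma~\ref{sep} it suffices to build a $Q$-oracle. For a side $\sigma\in\{L,R\}$, let $\F^\sigma$ consist of the vectors $x\mapsto d_{H-Q}(u,q_x^\sigma)$, and let $\G^\sigma$ consist of the vectors $y\mapsto d_{H-Q}(q_y^\sigma,v)$. Lemmas~\ref{bitonic} and~\ref{links} apply to these families. We write $\alpha_I^\sigma$ for the map $\pi_I$ of $\F^\sigma$, and $\beta_I^\sigma$ for that of $\G^\sigma$. Let $A_I$ be the set of vertices active for $I$ in $\F^L$ or $\F^R$, and define $B_I$ likewise from $\G^L$ and $\G^R$. Both sets contain the ports of $I$. With $n_I=|A_I|+|B_I|$, the sum of $n_I$ over a level is $O(|H|)$.

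\paragraph{Data structure.} We store the following.
\begin{enumerate}
\item For each pair of sides $(\sigma,\sigma')$, the structure of Lemma~\ref{search} for $\F^\sigma$ and $\G^{\sigma'}$. Here $M(x,y)$ is the length of the walk that enters $q_x$ from $q_x^\sigma$, follows the shortest path in $H$ to $q_y$, and leaves to $q_y^{\sigma'}$.
\item For each node $I$, vertex $u'\in A_I$, child $I'$ and side $\sigma$, the vertex $\alpha_{I'}^\sigma(u')$ and its distance from $u'$ in $H-Q$. Every vertex stores the same for the root.
\item For each $u'\in A_I$, the distance $d_H(u',q_e)$ for every index $e$ that is an end of a child of $I$.
\item The symmetric information for the sets $B_I$.
\end{enumerate}
The total size is $O(\rho^2Kh|H|)$.

\paragraph{Query.} For each $(\sigma,\sigma')$, run the search. At each live internal node $I$, part 2 and its counterpart give $u'=\alpha_I^\sigma(u)$ and $v'=\beta_I^{\sigma'}(v)$, with their distances from $u$ and to $v$, in constant time. For each selected child $I'$, consider the estimates
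\begin{equation}\label{est}
d_{H-Q}(u,u')+\delta+d_{H-Q}(v',v),
\end{equation}
where $\delta=d_H(u',q_e)+d_H(q_e,v')$ and $e$ is an end of $I$ or of $I'$. Return the smallest estimate. This takes $O(h\tau)$ time.

\paragraph{Query correctness.} Every estimate is the length of a walk. Suppose the shortest $u$-to-$v$ path $P$ meets $Q$. Consider the sides on which $P$ first enters $Q$ and last leaves it. By uniqueness of $P$, for these sides $q_{x^*}$ and $q_{y^*}$ are the first and last vertices of $P$ on $Q$.

Let $I$ be the lowest internal node containing $x^*$ and $y^*$, and let $I'$ be its child containing $y^*$. Then $I$ is live, $I'$ is selected, and $P$ passes through $u'$ before $Q$ and through $v'$ after $Q$. So an estimate is exact if $P$ visits an end of $I$ or $I'$. This happens if $I'$ is a leaf. Otherwise $x^*\notin I'$.

So far the graph could be directed. If it is undirected, $P$ contains the part of $Q$ between $q_{x^*}$ and $q_{y^*}$, and hence an end of $I'$. Taking $\rho=2$ in Lemma~\ref{sep} proves the following.

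\begin{theorem}\label{undirected}
Every undirected weighted planar graph with $n$ vertices has a distance oracle of size $O(n\log^2n)$ and query time $O(\log^2n)$.
\end{theorem}

\section{An oracle for directed graphs with near-optimal tradeoffs}\label{sec:dir}

In a directed graph we know only this: if $P$ visits $q_x$ and later $q_y$ with $x<y$, then $P$ contains $q_x\dots q_y$. We continue the analysis above in the remaining case, where $P$ visits no end of $I$ or $I'$. We identify an interval with its subpath of $Q$.

Let $e=\max I'$, and split $I$ into $I^-=\{x\in I:x\le e\}$ and $I^+=\{x\in I:x>e\}$. Then $x^*\in I^+$, as otherwise $P$ would contain the first vertex of $I'$. Also $P$ visits no vertex of $Q$ outside $I$, as otherwise it would contain an end of $I$. Finally, $P$ never visits $I^+$ after $I^-$, as it avoids $q_e$.

We say that a path \emph{descends across $(I,e)$} if it visits $I^+$ and later $I^-$, never visits $I^+$ after $I^-$, and avoids $q_e$ and $Q\setminus I$. It remains to compute $d_H(u',v')$ when the shortest path descends. We need two tools.

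\begin{lemma}\label{range}
For bitonic families $\F,\G$, a structure of size $O(\rho^4hK(\|\F\|+\|\G\|))$ returns $\min_{x\in X}(f(x)+g(x))$ for any $f\in\F$, $g\in\G$ and interval $X$ in $O(h^2\tau)$ time.
\end{lemma}
\begin{proof}
A \emph{span} is a union of consecutive children of a node. For each span, apply Lemma~\ref{search} to the vectors restricted to it, using the part of the tree below it. Take $M$ to be zero on the diagonal and $\infty$ elsewhere. Each node lies below $O(\rho^2h)$ spans.

Each class on a node points to its class on each span of that node. With every pointer between classes we store the difference between the values at the first indices of the two intervals. Every vector stores its first value and its class on the root. We thus know $f$ and $g$ at the live leaves. The interval $X$ is a union of $O(h)$ spans, and we search each of them.
\end{proof}

The second tool is the discrete form of the $c$-transform from optimal transport. Let $Z,Z'$ be ordered sets, each with its tree of intervals. Let $C$ be a \emph{Monge} matrix on $Z\times Z'$, meaning that
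\[C(z_1,z_1')+C(z_2,z_2')\le C(z_1,z_2')+C(z_2,z_1')\quad\text{for } z_1<z_2,\ z_1'<z_2'.\]
For a vector $f$ on $Z'$ define $f^C(z)=\max_{z'}(f(z')-C(z,z'))$.

\begin{lemma}\label{transform}
If $\F$ is bitonic, then so is $\F^C=\{f^C:f\in\F\}$. Moreover, $\|\F^C\|=O(\rho h\|\F\|+\|\mathcal C\|)$, where $\mathcal C$ is the family of columns $C(\cdot,z')$.
\end{lemma}
\begin{proof}
By the Monge inequality, for any vector the leftmost maximizer $z'$ is nondecreasing in $z$.

Suppose $f^C-g^C$ alternates at $z_1<z_2<z_3<z_4$. Shift $g$ so that the four differences are nonzero and alternate in sign. Let $z_i'$ be the leftmost maximizer at $z_i$ for the vector $\max(f,g)$. Then $z_1'\le\dots\le z_4'$, and $(f-g)(z_i')$ has the sign of $(f^C-g^C)(z_i)$. So $f-g$ is not bitonic, a contradiction.

Now fix a node $J$ of the tree on $Z$ and a vector $f$. If the maximizer is the same throughout $J$, then $f^C$ equals a constant minus a column on $J$. This accounts for at most $\|\mathcal C\|$ classes overall.

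Otherwise, let $J'$ be the lowest node of the tree on $Z'$ that contains the maximizers of all $z\in J$. On $J$, the vector $f^C$ equals the transform of the restriction of $f$ to $J'$. So its class is determined by $J$ and by the class of $f$ on $J'$. The maximizer for this restriction passes from one child of $J'$ to another at most $\rho-1$ times over all of $Z$, and one of these moves occurs inside $J$. Hence each class on each node $J'$ accounts for at most $\rho-1$ classes per level.
\end{proof}

\begin{lemma}\label{descend}
For every $(I,e)$ there is a structure of size $O(\rho^5h^3Kn_I)$ that, given $u\in A_I$ and $v\in B_I$, returns an upper bound on $d_H(u,v)$ in $O(h^2\tau)$ time. The bound is exact if the shortest $u$-to-$v$ path descends across $(I,e)$.
\end{lemma}
\begin{proof}
Let $I=[i,j]$, $H^+=H-(Q\setminus I^+)$ and $H^-=H-(Q\setminus I^-)$. Order the ports of $I^+$ and of $I^-$ as
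\[Z=(q_{e+1}^L,\dots,q_j^L,q_j^R,\dots,q_{e+1}^R),\qquad Z'=(q_e^L,\dots,q_i^L,q_i^R,\dots,q_e^R).\]
For $z\in Z$ and $z'\in Z'$ define
\[f_u(z')=d_{H^+}(u,z'),\qquad g_v(z)=d_{H^-}(z,v),\qquad C(z,z')=d_{H-Q}(z,z').\]
The ports $Z'$ lie in order on a face of $H^+$, and the ports $Z$ lie in order on a face of $H^-$. So $\{f_u\}$ and $\{g_v\}$ are bitonic. In $H-Q$, the paths from $z_1$ to $z_2'$ and from $z_2$ to $z_1'$ meet by $(*)$. Exchanging their suffixes shows that $C$ is Monge.

\emph{Size.} We apply Lemma~\ref{links} to the vectors $g_v$ for $v\in B_I\cup I^-$, a set of size $O(n_I)$. Consider an arc $wv$ of $H^-$. If $w\in I^-$, link $v$ to $w$. Otherwise link $v$ to $\beta_I^L(w)$ and to $\beta_I^R(w)$. The length of such a link is that of the shortest path in $H-Q$ to $w$, plus the arc $wv$. Every link is the length of a walk in $H^-$, so the required inequalities hold.

To see that some link is tight at $z\ne v$, let $wv$ be the last arc of the shortest $z$-to-$v$ path in $H^-$. The case $w\in I^-$ is clear. Otherwise, the maximal subpath that ends at $w$ and avoids $Q$ starts at a port of $I$, on some side $\sigma$. It is a shortest path in $H-Q$, so it passes through $\beta_I^\sigma(w)$.

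Hence $\|\{g_v\}_{v\in B_I}\|=O(hn_I)$. The same argument in $H-Q$ gives $\|\mathcal C\|=O(hn_I)$, since $Z'\subseteq B_I$. The reversed argument in $H^+$ gives $\|\{f_u\}_{u\in A_I}\|=O(hn_I)$. By Lemma~\ref{transform}, the family $\{f_u^C\}$ is bitonic and $\|\{f_u^C\}\|=O(\rho h^2n_I)$. We store the structure of Lemma~\ref{range} for $\{f_u^C\}$ and $\{g_v\}$.

\emph{Query.} Call $z\in Z$ \emph{valid} for $v$ if the shortest $z$-to-$v$ path in $H^-$ meets $I^-$. The valid ports form a cyclic interval. Indeed, suppose that in cyclic order $z_1,z_3$ are valid and $z_2,z_4$ are not. The paths from $z_2,z_4$ avoid $I^-$. By uniqueness of shortest paths they also avoid the paths from $z_1,z_3$ up to $I^-$. As $I^-$ is connected, this contradicts $(*)$. Each $v$ stores its valid ports as at most two intervals. We return the minimum of $f_u^C(z)+g_v(z)$ over valid $z$, or $\infty$ if there is none.

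\emph{Correctness.} Let $z$ be valid, and let $z'$ be the port from which its path first enters $I^-$. Then $g_v(z)\ge C(z,z')+d_H(z',v)$ and $f_u^C(z)\ge f_u(z')-C(z,z')$. The sum is at least $d_H(u,z')+d_H(z',v)\ge d_H(u,v)$.

If the shortest $u$-to-$v$ path descends, let $z$ be the port by which it last leaves $I^+$. Its suffix from $z$ is the shortest path in $H^-$ and meets $I^-$, so $z$ is valid. Its prefix up to $z$ lies in $H^+$, and $f_u^C(z)\le d_{H^+}(u,z)$ by the triangle inequality. So $f_u^C(z)+g_v(z)\le d_H(u,v)$.
\end{proof}

\paragraph{The data structure.} To the $Q$-oracle of Section~\ref{sec:oracle} we add the structure of Lemma~\ref{descend} for every internal node $I$ and every $e$ that ends a child of $I$ other than the last. For each selected child $I'$ other than the last, the query also uses the answer of the structure $(I,\max I')$ on $(u',v')$ as $\delta$ in~\eqref{est}. This covers the remaining case.

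\paragraph{Space and query time.} Summing over $e$ and $I$, the $Q$-oracle has size $O(\rho^6h^4K|H|)$. A query uses $O(h)$ of the new structures and takes $O(h^3\tau)$ time. By Lemma~\ref{sep}, $G$ has a distance oracle with
\begin{equation}\label{bounds}
\text{size } O(\rho^7h^5Kn)\quad\text{and query time } O(h^4\tau).
\end{equation}
Section~\ref{sec:fan} gives, for every integer $\tau\ge1$, a selection step with $K=O(\rho^{8\tau+3}n^{3/\tau})$. This yields our main result.

\begin{theorem}\label{main}
Every directed weighted planar graph with $n$ vertices and no negative cycles has an exact distance oracle of size $O(n\log^5n)$ and query time $O(\log^4n)$. For every $t\ge1$, which may depend on $n$, it has one of size $O(n^{1+1/t}+n\log^5n)$ and query time $O(t^9)$.
\end{theorem}
\begin{proof}
For the first claim take $\rho=2$ and $K=\tau=1$ in~\eqref{bounds}. For the second, let $\tau=\lceil40t\rceil$. If $\tau^2>\log_2 n$, the first oracle suffices. Otherwise take $\rho=\lceil n^{1/\tau^2}\rceil\le n^{2/\tau^2}$, so that $h=O(\tau^2)$ and the query time is $O(\tau^9)$. Since $\rho^{8\tau+10}\le n^{36/\tau}$ and $h^5=O(2^\tau)=O(n^{1/\tau})$, the size is $O(n^{1+40/\tau})$.
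\end{proof}

Taking $t=1/\epsilon$ and $t=\varphi(n)^{1/9}$ gives the other two tradeoffs.

\begin{corollary}\label{cor:tradeoffs}
There are oracles with $\langle$space, query time$\rangle$ equal to $\langle O(n^{1+\epsilon}),O(1)\rangle$ for any constant $\epsilon>0$, and to $\langle n^{1+o(1)},O(\varphi(n))\rangle$ for any function $\varphi(n)\to\infty$.
\end{corollary}

\subsection{Dealing with large fan-out}\label{sec:fan}

We now give the selection step for a node $I$ with children $I_1,\dots,I_r$, where $7\le r\le\rho$. Restrict all vectors to $I$, so that a class is a single vector up to a constant. For a class $a$ of $\F$, let $\omega_a(y)=\min_{x\in I}(a(x)+M(x,y))$. The \emph{winner} of a class $c$ of $\G$ is the child that contains the minimizer of $\omega_a+c$. It suffices to list six children that include the winner.

Put a marker $p_j$ just before each $I_j$, with $p_{r+1}=p_1$. Apply Lemma~\ref{markers} with $\eta$ small enough to preserve all these minimizers, and set $\Delta_j(c)=\hat c(p_{j+1})-\hat c(p_j)$. For every $j$, different classes have different values of $\Delta_j$. Call two sets of classes \emph{separated} if, for every $j$, the $\Delta_j$-values of one set are all smaller than those of the other.

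\begin{lemma}\label{six}
For fixed $a$, two separated sets $X,X'$ have at most six winners in common.
\end{lemma}
\begin{proof}
For $c\in X$ and $c'\in X'$, put $D=\hat c'-\hat c$. The signs of $D(p_{j+1})-D(p_j)$ do not depend on $c$ and $c'$. As $D$ is bitonic, they divide the children into one rising and one falling cyclic run.

We claim that $D$ is monotone on a run, once its first and last child are removed. Say the run rises from marker $p$ to marker $p'$. Let $p^+$ be the marker after $p$ and $p^-$ the marker before $p'$. Every $x$ between $p^+$ and $p^-$ has $D(p)<D(x)<D(p')$, since otherwise $p,p^+,x,p'$ or $p,x,p^-,p'$ would alternate. If such an $x$ preceded such an $x'$ with $D(x)>D(x')$, then $p,x,x',p'$ would alternate. This proves the claim.

Among seven common winners, three are not first or last in a run, and two of those are in the same run. By symmetry let it be the rising one. Take $c\in X$ with its minimizer $x$ in the earlier child, and $c'\in X'$ with its minimizer $x'$ in the later child. Adding the two optimality conditions gives $D(x')<D(x)$, a contradiction.
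\end{proof}

Let $N=O(n)$ be the number of classes and let $B=\lceil N^{1/\tau}\rceil$. Given a set $X$ of classes, sort it by each $\Delta_j$ and cut each sorted list into at most $B$ \emph{buckets} of size at most $\lceil|X|/B\rceil$. A \emph{cell} is a nonempty intersection of one bucket for each $j$.

We count the cells by a VC-dimension argument, as in~\cite{LiP,FMW}. Describe a cell by the set of bucket boundaries below it. Two boundaries with the same $j$ cannot be shattered. Neither can four with different $j$, because the difference of two classes would then rise, fall, rise and fall. By the Sauer--Shelah lemma~\cite{Sau}, a set system of VC-dimension at most $3$ on $m$ elements has $O(m^3)$ sets. So there are $O((\rho B)^3)$ cells.

Fix $a$, and call a cell \emph{heavy} if its classes have at least seven different winners. Cells that share no bucket are separated. By Lemma~\ref{six}, a maximal collection of heavy cells that pairwise share no bucket has at most $\binom\rho7$ members. So there are at most $\rho^8$ buckets such that every heavy cell lies in one of them.

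The class $a$ stores a table for $X$, starting with the set of all classes. For a cell that is not heavy, the table lists its winners. For a heavy cell, it gives the index $j$ of one of these buckets containing it, and points to a table built recursively for that bucket. Once $|X|\le B$, all cells are singletons. Hence the depth is at most $\tau$, and $a$ stores $O(\rho^{8\tau}(\rho B)^3)$ words.

The class $c$ stores a trie over sequences $j_1,j_2,\dots$ of length less than $\tau$. Such a sequence determines a set $X$, by repeatedly passing to the bucket of $c$ in the given order. The trie holds the number of the cell of $c$ in that set, and has $O(\rho^\tau)$ nodes. A query walks down the tables and the trie together in $O(\tau)$ time. Thus $K=O(\rho^{8\tau+3}n^{3/\tau})$, as claimed.

\paragraph{Construction time.} For integer lengths, the oracles of Theorem~\ref{main} can be built in polynomial time. Only two steps are not direct enumerations. The point $\lambda$ of Lemma~\ref{tripod} is found by trying all faces of the arrangement of the $O(n)$ lines that bound the sets $\Lambda_i$. The coefficients of Lemma~\ref{markers} are fixed one at a time. Each polynomial there is affine in every variable and comes with a point where it is nonzero, so keeping it nonzero forbids at most one value of the next coefficient.

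\section{A lower bound}\label{sec:lower}

We use the cell-probe model, in which a query pays only for the memory cells it reads. The counting argument treats many queries at once, following P\v{a}tra\c{s}cu and Thorup~\cite{PT}, P\v{a}tra\c{s}cu~\cite{Pat} and Larsen~\cite{Lar}. The shortest paths in our graph are digital lines in the style of Christ, P\'alv\"olgyi and Stojakovi\'c~\cite{CPS}.

\begin{theorem}\label{lower}
Let $w\ge\log_2 n$ and $n\le S\le2^w$. A deterministic exact oracle that stores undirected $n$-vertex planar graphs with integer lengths $O(n^{3/2})$ in $S$ cells of $w$ bits must read $\Omega(\log n/\log(Sw/n))$ cells on some query.
\end{theorem}
\begin{proof}
Suppose every query reads at most $T$ cells. We may assume that $n$ is large and $T\le w$. Let $b=w^7$, and let $X=b^d$ be the largest power of $b$ with $(X+1)^2\le n$. If $d<2$, the claimed bound is a constant, so assume $d\ge2$. Put $Y=X+1$ and $m=XY/b\ge n/(4b^3)$.

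\emph{The graph.} The vertices are $(x,y)$ for $0\le x\le X$ and $y\in\mathbb Z_Y$, padded with isolated vertices. \emph{Gap} $x$ lies between columns $x$ and $x+1$. In it, $(x,y)$ is joined to $(x+1,y)$ by an edge of length $Y^3$, and to $(x+1,y+1)$ by a \emph{rising} edge of length $Y^3+Y\cdot\mathrm{rev}(x)+\xi(x,y)$. Here $\mathrm{rev}$ reverses the $d$ base-$b$ digits, and the bits $\xi(x,y)$ are the input. The graph is drawn on a cylinder, so it is planar.

For $y\in\mathbb Z_Y$ and $0\le\theta<X$, the \emph{line} $(y,\theta)$ starts at $(0,y)$ and rises exactly in the gaps $x$ with $\mathrm{rev}(x)<\theta$. Every prefix of a line is a shortest path. Indeed, an extra edge costs more than all rises together, the endpoints fix the number of rises, and the line rises in the cheapest gaps.

The query $(y,\theta,x)$, with $0\le x<X$, asks for the length of this line up to column $x$. Its answer reveals a linear form in $\xi$ over $\mathbb F_2$, namely the sum of the bits along the prefix. The \emph{rank} of a set of queries is the rank of their forms.

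\emph{Few cells resolve low rank.} A set of cells \emph{resolves} a query if the query reads no other cell. The addresses and contents of $mT$ cells determine the resolved queries and their answers, and there are at most $2^{2mTw}$ such descriptions. A description that resolves rank $r$ is consistent with at most a $2^{-r}$ fraction of the inputs. So we can fix an input for which every set of $mT$ cells resolves rank at most $2mTw+1$.

\emph{Low rank means few keys.} For $1\le j<d$, divide the gaps into aligned \emph{$j$-blocks} of length $b^j$. A \emph{segment} is the part of a line in a block. It is determined by its block, its starting height and its number of rises. The \emph{$j$-key} of $(y,\theta,x)$ is the segment of its line in the $j$-block just before the one containing gap $x$, if there is such a block. We claim that a set of queries of rank $r$ has at most $2r+m$ different $j$-keys.

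At most $XY/b^j\le m$ segments have no rise. The other segments of a block have linearly independent forms. Indeed, a segment with $i$ rises uses an edge in the $i$th cheapest gap that no other segment with at most $i$ rises uses. At least half of the keys with a rise lie in blocks of the same parity. Pick one query for each of these keys. In a linear dependence among them, consider the last block that holds a key. Queries with earlier keys end before this block, so we would get a dependence among its segments. This proves the claim.

\emph{Spread tuples.} The \emph{$j$-candidates} of a query are the $j$-keys of the $b$ queries obtained by varying the digit of weight $b^j$ in $x$. For a uniformly random query, a fixed segment is the $j$-key with probability at most $(b^j/X)\cdot b^{-j}\cdot(1/Y)$. The three factors account for the block, the number of rises and the height. So it is a $j$-candidate with probability at most $b/(XY)=1/m$.

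Call an $m$-tuple of queries \emph{spread} if, for every $j$, each segment is a $j$-candidate of at most $w$ of them. There are at most $2dn$ segments, and in a random tuple each violates this with probability at most $1/w!$. So at least half of all $(XYb^d)^m$ tuples are spread.

\emph{Counting.} Fix a set of $mT$ cells. We count the spread tuples whose queries it all resolves. First choose the $m$ lines, in at most $(XY)^m$ ways. Then choose the digits of the $m$ values $x$, for $j=d-1,\dots,0$. When $j\ge1$, the earlier choices determine the $j$-candidates. The number of possible digits for a query is at most one more than the number of its candidates that are $j$-keys of resolved queries. There are at most $7mTw$ such keys, and each is a candidate of at most $w$ queries. By the inequality of arithmetic and geometric means, digit $j$ has at most
\[(1+7Tw^2)^m\le(8w^3)^m\le b^{m/2}\]
choices for the whole tuple. The last digit has $b^m$ choices. Every tuple is resolved by some set of $mT$ cells, so
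\[\tfrac12\,b^{dm}\le\binom{S}{mT}\,b^{m}\,b^{(d-1)m/2}.\]
Thus $b^{(d-1)/2}\le2(eS/m)^T$. Since $(d-1)\log b=\Omega(\log n)$ and $\log(eS/m)=O(\log(Sw/n))$, the theorem follows.
\end{proof}

Together with Theorem~\ref{main}, this gives the following.

\begin{corollary}
Let $w=\Theta(\log n)$, $n\log^5n\le S\le n^2$ and $t=\log n/\log(S/n)$. The best query time of an exact planar distance oracle of size $O(S)$ is $\Omega(t)$ and $O(t^9)$. Constant query time is impossible with space $n^{1+o(1)}$, and space $\tilde O(n)$ forces query time $\Omega(\log n/\log\log n)$.
\end{corollary}

\section{Final remarks}

Three questions remain. The first is whether the optimal query time is $\Theta(t)$. All sources in our lower bound lie on one face, and for such queries Lemma~\ref{links} gives size $O(\rho hn)$ and query time $O(h)$. A stronger lower bound would therefore need other queries. The second is whether polylogarithmic query time is possible with strictly linear space, which Theorem~\ref{lower} does not exclude. The third is whether our oracles can be built in nearly linear time, perhaps with the methods of~\cite{MP}.

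\end{document}
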